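\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ex}[theorem]{Example}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\mathsf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ham}{Ham}
\DeclareMathOperator{\ms}{ms}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CF}{CF}
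\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Spectrally-large scale geometry via independence of coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hamiltonian diffeomorphism group of every closed weakly monotone symplectic manifold of dimension at least six contains infinite-dimensional quasi-flats, both for the spectral norm over $\bZ$ and for the Hofer norm. In particular, both diameters are infinite for every closed symplectic six-manifold. Feng and Zhang obtained such quasi-flats for Liouville domains with non-zero symplectic cohomology, and for closed manifolds containing a suitable Lagrangian. Our proof shows that the spectral invariants over the different fields $\bF_p$ can be prescribed independently. This also holds on Liouville domains, and it comes from a construction inside one Darboux ball.
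\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $(M,\omega)$ is a connected symplectic manifold of dimension $2n$. It is either a Liouville domain, or closed and \emph{weakly monotone}, meaning that no $A\in\pi_2(M)$ has $\omega(A)>0$ and $3-n\le c_1(A)<0$. A Hamiltonian is a smooth function $H$ with compact support in $[0,1]\times{\rm int}(M)$, and its flow $\varphi_H^t$ is defined by $\omega(\cdot,X_{H_t})=dH_t$. We write $H\#K$ and $\overline H$ for the Hamiltonians of the product flow and the inverse flow. The time-one maps form the group $\ham(M,\omega)$, which carries the Hofer norm
\[
\|\varphi\|_{\rm Hofer}=\inf_{\varphi_H^1=\varphi}\int_0^1\big(\max H_t-\min H_t\big)\,dt .
\]

Floer cohomology with coefficients in a ring $R$ assigns to $H$ the spectral invariant $c_R(H)$ of the unit. It equals $\min H$ when $H$ is autonomous and $C^2$-small. The spectral norm is
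\[
\gamma_R(\varphi)=\inf_{\varphi_H^1=\varphi}\big(-c_R(H)-c_R(\overline H)\big).
\]
For $R=\bF_p$ we write $c_p$ and $\gamma_p$. One has $\gamma_p\le\gamma_\bZ\le\|\cdot\|_{\rm Hofer}$, and the associated bi-invariant metrics are denoted by $d_{\gamma_R}$ and $d_{\rm Hofer}$. A map $f$ of metric spaces is a \emph{quasi-isometric embedding} if $A^{-1}d(x,y)-B\le d(f(x),f(y))\le A\,d(x,y)+B$ for some constants $A,B>0$.

\subsection{Closed manifold}

Let $I=(0,1)$, and let $W$ be a Liouville domain with $2c_1|_{\pi_2(W)}=0$. The main theorem of Feng and Zhang \cite{FZ25} says that $(C_c^\infty(I),d_\infty)$ embeds quasi-isometrically in $(\ham(W,\omega),d_{\gamma_2})$ exactly when $\SH^*(W;\bF_2)\ne0$.

On a closed manifold the counterpart of $\SH^*$ is quantum cohomology, which never vanishes, so one might hope that such an embedding always exists. Over a field this is false, since the spectral norm of $\mathbb CP^n$ is bounded \cite{EP03}. The closed version in \cite{FZ25} assumes an incompressible Lagrangian with further properties, and also that the spectral pseudo-norm descends from the universal cover to $\ham(M,\omega)$. We show that over $\bZ$ neither assumption is needed.

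\begin{thm}\label{thm-A}
Let $(M,\omega)$ be a closed weakly monotone symplectic manifold of dimension at least six. Every separable metric space, in particular $(C_c^\infty(I),d_\infty)$, admits a map to $\ham(M,\omega)$ which is a quasi-isometric embedding both for $d_{\gamma_\bZ}$ and for $d_{\rm Hofer}$. In particular, both metrics have infinite diameter.
\end{thm}

Theorem~\ref{thm-A} follows from a more precise statement. Let $c_{00}^+$ be the set of finitely supported sequences $a=(a_1,a_2,\dots)$ of non-negative numbers, and let $\|\cdot\|_\infty$ be the supremum norm.

\begin{prop}\label{prop-flat}
For $M$ as in Theorem~\ref{thm-A} there is a constant $C$ with the following property. For every $\eps>0$ there is a map $\Phi\colon c_{00}^+\to\ham(M,\omega)$ such that
\[
\|a-b\|_\infty-\eps\le d_{\gamma_\bZ}(\Phi(a),\Phi(b))\le d_{\rm Hofer}(\Phi(a),\Phi(b))\le C\|a-b\|_\infty .
\]
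\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-A} (assuming Proposition~\ref{prop-flat})]
By Aharoni's theorem \cite{Aha74}, every separable metric space has a bi-Lipschitz embedding in the positive cone of $c_0$. The map $(a_j)\mapsto(\max\{a_j-1,0\})$ sends this cone to $c_{00}^+$ and changes distances by at most $1$. Now compose with $\Phi$.
\end{proof}

\begin{ex}
Theorem~\ref{thm-A} applies to the following closed manifolds.
\begin{enumerate}
\item Every symplectic six-manifold, since weak monotonicity is automatic for $n=3$.
\item Every manifold with $n\ge3$ and $\omega|_{\pi_2(M)}=0$.
\item Every manifold with $n\ge3$ which is monotone or has $c_1|_{\pi_2(M)}=0$.
\end{enumerate}
\end{ex}

\subsection{Coefficients and Liouville domain}

The reason behind Theorem~\ref{thm-A} is that different characteristics impose no constraints on one another. This resembles weak approximation for the absolute values of a number field.

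\begin{thm}\label{thm-B}
Let $M$ be a Liouville domain or a closed weakly monotone manifold, of dimension at least six. For each prime $p$ let $H_p$ be a Hamiltonian, with $H_p=0$ for all but finitely many $p$. For every $\eps>0$ there is a single Hamiltonian $H$ such that, for all primes $p$,
\[
c_p(\overline H\#H_p)\ge-\eps\qquad\text{and}\qquad c_p(\overline{H_p}\#H)\ge-\eps .
\]
In particular, $|c_p(H)-c_p(H_p)|\le\eps$ and $d_{\gamma_p}(\varphi_H^1,\varphi_{H_p}^1)\le2\eps$.
\end{thm}

For Liouville domains this refines the theorem of Feng and Zhang: their quasi-flat can be made invisible in every odd characteristic.

\begin{cor}
Let $W$ be a Liouville domain of dimension at least six with $2c_1|_{\pi_2(W)}=0$ and $\SH^*(W;\bF_2)\ne0$. For every $\eps>0$ there is a quasi-isometric embedding $(C_c^\infty(I),d_\infty)\to(\ham(W,\omega),d_{\gamma_2})$ whose image has $d_{\gamma_q}$-diameter at most $\eps$ for every odd prime $q$.
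\end{cor}

\begin{proof}
Take the embedding of \cite{FZ25}. To each point of its image apply Theorem~\ref{thm-B} with error $\eps/4$, where $H_2$ generates that point and $H_q=0$ for odd $q$.
\end{proof}

\subsection{Summary of current art}

That the Hofer diameter of a closed symplectic manifold is always infinite is a well-known conjecture \cite[Problem 20]{MS17}. Earlier constructions of quasi-flats on closed manifolds start from special global geometry. Usher \cite{Ush13} and Kislev--Shelukhin \cite{KS21} use an autonomous flow without non-constant contractible orbits. Sun \cite{Sun24} and Feng--Zhang \cite{FZ25} use heavy hypersurfaces around a Lagrangian.

The closest results concern integer coefficients. Kawamoto and Shelukhin \cite{KS24} proved that $\gamma_\bZ$ is unbounded on $\mathbb CP^n$ for $n\ge2$ by comparing two characteristics, and we take this idea from them. Jo and Kang \cite{JK26} found infinite-dimensional quasi-flats for $\gamma_\bZ$ on monotone manifolds with a suitable hyperplane section of low degree. These include many Grassmannians and Fano complete intersections. They also put forward the conjecture that $\gamma_\bZ$ is unbounded on every closed symplectic manifold. Theorem~\ref{thm-A} proves this conjecture and the Hofer diameter conjecture for weakly monotone manifolds of dimension at least six.

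Our construction is local. In a bounded region of $\bR^{2n}$, the complement of a fine net of parallel Lagrangian planes has small capacity. We replace each plane by an immersed Lagrangian which behaves like the plane tensored with the complex $\bZ\xrightarrow{\,p\,}\bZ$. In characteristic $p$ the complement of the new net still has small capacity, while in every other characteristic the net can be ignored. The use of such complexes to make symplectic invariants depend on the characteristic goes back to Abouzaid--Seidel \cite{AS10} and Lazarev--Sylvan \cite{LS23}, in the setting of Weinstein domains. The local computation is done with Tamarkin's microlocal sheaves \cite{Tam18}.

\begin{remark}
We fall short of the full conjectures in two ways. First, the construction uses $n\ge3$ in an essential way, and we prove nothing in lower dimension. Second, we use classical Floer theory and therefore assume weak monotonicity. The foundations of Bai and Xu \cite{BX26} may remove this assumption, but we have not checked Lemmas~\ref{lem-local} and~\ref{lem-loop} in their setting. We also do not decide whether the spectral norm over a \emph{field} is unbounded on every closed aspherical manifold.
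\end{remark}

\section{Hamiltonian Floer theory and spectral invariant}

\subsection{Spectral invariants}

We use the cohomological conventions of \cite{FZ25}. The action of a capped orbit $[x,u]$ is $-\int u^*\omega+\int H$, the differential increases the action, and the \emph{level} of a cochain is the least action occurring in it. The invariant $c_R(\alpha,H)$ is the supremum of the levels of cocycles representing the class $\alpha$, and $c_R(H)=c_R(1,H)$. The following properties are standard; see \cite{HS95,MS12,Oh15} for closed manifolds and \cite{FS07} for Liouville domains.
\begin{enumerate}
\item[(P1)] $c_R(0)=0$, and $\int_0^1\min(H_t-K_t)\,dt\le c_R(\alpha,H)-c_R(\alpha,K)\le\int_0^1\max(H_t-K_t)\,dt$.
\item[(P2)] $c_R(\alpha,H\#K)\ge c_R(\alpha,H)+c_R(K)$.
\item[(P3)] $c_R(H)$ is invariant under conjugation, and depends only on the mean of $H$ and the homotopy class of its flow. In particular $c_R(H\#K)=c_R(K\#H)$.
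\item[(P4)] $c_\bZ(H)\le c_p(H)$, by reduction of cocycles modulo $p$.
\end{enumerate}

\begin{dfn}
Write $H\preceq_p^\eps K$ if $c_p(\overline H\#K)\ge-\eps$. Write $H\approx_p^\eps K$ if both $H\preceq_p^\eps K$ and $K\preceq_p^\eps H$.
\end{dfn}

By (P1), $H\le K+\eps$ implies $H\preceq_p^\eps K$. By (P2) and (P3), these relations are transitive and can be multiplied using $\#$, with the errors adding up. Moreover, $H\approx_p^\eps K$ implies $\overline H\approx_p^\eps\overline K$. For a fixed number $\ell$ of autonomous Hamiltonians in a $C^1$-bounded family, the formula for $\#$ gives the uniform estimate
\begin{equation}\label{eq-trotter}
\frac{F_1}{N}\#\cdots\#\frac{F_\ell}{N}=\frac{F_1+\dots+F_\ell}{N}+O(N^{-2}).
\end{equation}

We need two further facts from Floer theory. Put $V=\bR^n$.

\begin{lemma}\label{lem-local}
Let $B\Subset B^+$ be concentric balls in $T^*V$. Suppose that $\overline{B^+}$ is symplectically embedded in the interiors of $M$ and $M'$, each a Liouville domain or a closed weakly monotone manifold. There is $t_0>0$ such that, for every prime $p$ and every $H$ supported in $[0,1]\times B$ with $|H|\le t_0$, the number $\min\{c_p(H),0\}$ is the same in $M$ and in $M'$.
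\end{lemma}

\begin{lemma}\label{lem-loop}
Let $M$ be closed, and let $p,q$ be primes which do not divide the order of the torsion subgroup of $H^*(M;\bZ)$. If $L$ generates a loop in $\ham(M,\omega)$, then $c_p(L)+c_q(\overline L)\le0$.
\end{lemma}

\subsection{Sheaves}

Fix a field $\bK$; all functors are derived. For a manifold $X$, Tamarkin's category $\cT(X)$ consists of the objects $F\in D^b(X\times\bR_t;\bK)$ for which the natural map $F*\bK_{[0,\infty)}\to F$ is an isomorphism \cite{Tam18,GS14}. We write $\star$ for tensor product in $X$ combined with convolution in $t$. We write $\pi_!$ for the direct image along $X$ or along a factor of $X$, and $F_x\in\cT({\rm pt})$ for the restriction to a point.

For a function $h$ on $X$ put $\e^h=\bK_{\{t+h\ge0\}}$. If $h\ge h'$, restriction gives a morphism $\e^h\to\e^{h'}$. In particular, for $a\ge0$ there is a morphism $\tau_a\colon F\to T_aF:=F\star\e^{-a}$. Its cone is denoted by $F/\tau_a$.

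The reduced microsupport $\ms(F)\subset T^*X$ is the closure of
\[
\{(x,\xi/\tau)\mid (x,t;\xi,\tau)\in SS(F),\ \tau>0\}.
\]
The object $F$ vanishes over any open set above which $\ms(F)$ is empty. Multiplication by $\e^h$ translates $\ms(F)$ by $dh$.

Kernels in $\cT(V\times V)$ compose like matrices, with identity $\one$. We use objects of $\cT(V)$ either as \emph{columns} $Q$ or as \emph{rows} $P$, paired by $\langle P,Q\rangle=\pi_!(P\star Q)$. The columns and rows of a kernel are its restrictions to $V\times\{z\}$ and $\{z\}\times V$. \emph{For a row, we reverse the sign of $\xi$ in the definition of $\ms$.} We use the following known results.

\begin{enumerate}
\item[(S1)] \cite{GKS12,GS14,Kuo23}. Let $H$ be a compactly supported Hamiltonian on $T^*V$ plus a constant. It has a kernel $\cK_H$, with $\cK_{H\#K}\cong\cK_H\circ\cK_K$, and $\cK_a=T_a\one$ for constants. One has $\ms(\cK_H\circ Q)=\varphi_H^1(\ms Q)$ and $\ms(P\circ\cK_H)=(\varphi_H^1)^{-1}(\ms P)$. For autonomous $H$, the objects $\cK_{sH}\circ Q$ are the slices of a sheaf on $V\times\bR_t\times\bR_s$ with microsupport in $\{\sigma=-\tau H(x,\xi/\tau)\}$, where $\sigma$ is dual to $s$. The same holds for rows. For $H\le K$ there are continuation morphisms $\cK_H\to\cK_K$, compatible with composition.

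\item[(S2)] \cite[Theorems 3.5 and 3.6]{Tam18}. The Fourier transform $\widehat Q_\eta=\pi_!(Q\star\e^{-x\cdot\eta})$ is inverted by the kernel $\e^{x\cdot\eta}[n]$, and $\ms(\widehat Q)=\{(\xi,-x)\mid(x,\xi)\in\ms(Q)\}$.

\item[(S3)] \cite[Section 4]{AI20}. If $G\in\cT(X\times\bR_s)$ satisfies $SS(G)\subset\{|\sigma|\le\lambda\tau\}$ for $s$ near $[0,1]$, then for $a>2\lambda$ the morphism $\tau_a$ of $G|_{s=1}$ factors through a translate of $G|_{s=0}$.

\item[(S4)] \cite[Appendix E]{GV24}; see also \cite[Section 3.2]{Asa24}. Let $\bT$ be an $n$-torus and let $H$ be a Hamiltonian on a disk cotangent bundle $D^*\bT$. Define kernels on $\bT$ in the same way. Then $c_\bK(H)$ is the supremum of those $a$ for which some morphism $T_a\one\to\cK_H$ has non-zero composite with the continuation morphism $\cK_H\to T_b\one$, $b\gg0$. Since $\bT$ is spin, this holds over every field.
\end{enumerate}

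Define the \emph{size} $\|F\|\in[0,\infty]$ as the infimum of those $a$ for which $\tau_a$ acts by zero on the cohomology of every stalk of $F$.

\begin{lemma}\label{lem-size}
\begin{enumerate}
\item Size is subadditive in exact triangles. If the morphism $\tau_a$ of $F$ factors through a translate of $G$, then $\|F\|\le\|G\|+a$.
\item $\|\pi_!F\|\le(d+1)\|F\|$ for $d$-dimensional fibers, and $\|F\star G\|\le2\|G\|$. If $\cC$ is a kernel and $a>(2n+3)\|\cC\|$, then $\tau_a$ acts by zero on $\Hom(\one,\cC[i])$.
\item If $\|F/\tau_s\|<s$, then $\|F\|\le\|F/\tau_s\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. For (2), use the hypercohomology spectral sequences. Compactly supported cohomology on a $d$-manifold has cohomological dimension $d$, convolution has one-dimensional fibers, and sheaves on a $(2n+1)$-manifold have flabby dimension at most $2n+2$.

For (3), note that the stalk of $F$ at $(x,t)$ is $R\Gamma_c((-\infty,t];F_x)$. So every cohomology class $v$ of a stalk is killed by some $\tau_b$. Let $\|F/\tau_s\|<a<s$. Then $\tau_a$ kills the kernel of $\tau_s$. Hence, if $b\ge s$ and $\tau_bv=0$, then $\tau_{b-s+a}v=0$. Iterating gives $\tau_sv=0$, and then $\tau_av=0$.
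\end{proof}

For autonomous $H\ge0$ put $\cC_H=\Cone(\one\to\cK_H)$.

\begin{lemma}\label{lem-cone}
\begin{enumerate}
\item $\ms(\cC_H\circ Q)\subset\supp H\cap\big(\ms Q\cup\varphi_H^1(\ms Q)\big)$. If $H$ has compact support, then $SS(\cC_H\circ Q)$ contains no non-zero covector with $\tau=0$. The corresponding statements hold for rows.
\item If $0\le g\le1$ and $g=1$ near $\ms(P)$, then $P\circ\cC_{sg}\cong P/\tau_s$. The same holds for columns.
\item If $\ms(P)$ and $\ms(Q)$ are disjoint and one of them is compact, then $\langle P,Q\rangle=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The microsupport of a cone lies in the union of the microsupports of the two terms. It remains to exclude a non-zero covector $\zeta$ near which $\tau H(x,\xi/\tau)$ vanishes. Let $G$ be the family from (S1). Up to shift, $\cC_H\circ Q$ is the direct image of $G$ along $s\in[0,1)$.

By \cite[Proposition 5.1.1]{KS90} it suffices to show that $R\Gamma_c((\cC_H\circ Q)\otimes\bK_\Sigma)=0$ for certain small half-open truncated cones $\Sigma\subset V\times\bR_t$. These can be chosen so that all non-zero covectors of $SS(\bK_\Sigma)$ point close to $-\zeta$. The microsupport estimates for tensor products and proper direct images then show that the direct image of $G\otimes\bK_{\Sigma\times\bR}$ on the $s$-line has microsupport in $\{\sigma=0\}$. So it is constant, and its compactly supported cohomology on $[0,1)$ vanishes.

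(2) The cone of $P\circ\cK_{sg}\to T_sP$ is $P\circ\cK_{sg}\circ\cC_{s(1-g)}$. By (1) its reduced microsupport is empty.

(3) This is Tamarkin's separation theorem. Say that $\ms(P)$ is compact, and choose a compactly supported $g$ equal to $1$ near $\ms(P)$ and to $0$ near $\ms(Q)$. Then $\langle P,Q\rangle/\tau_s\cong\langle P,\cC_{sg}\circ Q\rangle=0$. So $\tau_s$ is invertible on $\langle P,Q\rangle$. Since every class is killed by some $\tau_b$, the pairing vanishes.
\end{proof}

The next lemma says that a sheaf confined to a thin horizontal band pairs with other sheaves almost like a constant sheaf.

\begin{lemma}\label{lem-band}
Let $\Omega'\Subset\Omega$ be bounded convex open subsets of $V$ and let $r>0$. There is $s>0$ with the following property. Let $0\le\lambda\le r$, and let $Q$ be a column with
\[
\ms(Q)\cap\big(\Omega\times\{|\xi|<3r\}\big)\subset\{|\xi|\le\lambda\}.
\]
Then there is a column $Q'$ with compact reduced microsupport such that $\ms(Q')\cap T^*\Omega'\subset\ms(Q)\cap\{|\xi|\le\lambda\}$ and
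\[
\|\langle P,Q\rangle/\tau_s\|\le\|(\pi_!P)\star Q'_y\|+2\lambda\diam\Omega'
\]
for every $y\in\Omega'$ and every row $P$ with $\ms(P)\subset\Omega'\times\{|\xi|\le r\}$.
\end{lemma}

\begin{proof}
Let $g=g_1(x)g_2(\xi)$ be a product of cutoffs. Here $g_1$ is supported in $\Omega$ and equals $1$ near $\overline{\Omega'}$, and $g_2$ is supported in $\{|\xi|<3r\}$ and equals $1$ on $\{|\xi|\le2r\}$. Choose $s$ with $s|dg_1|\le r$. On $\{|\xi|\le r\}$, the time-$s$ map of $g$ preserves $x$ and is the identity over $\Omega'$.

Put $Q'=\cC_{sg}\circ Q$. Lemma~\ref{lem-cone} gives the claims about $\ms(Q')$. It also shows that $SS(Q')\subset\{|\xi|\le\lambda\tau\}$ over $\Omega'$, and that $\langle P,Q'\rangle\cong\langle P,Q\rangle/\tau_s$. Pull $Q'$ back by the linear contraction of $\Omega'$ to $y$, which is non-characteristic, and apply (S3). For $a>2\lambda\diam\Omega'$, the morphism $\tau_a$ of $Q'|_{\Omega'}$ factors through a translate of the constant family with fiber $Q'_y$. Now pair with $P$, which is supported over $\Omega'$.
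\end{proof}

\subsection{The local construction}

From now on $n\ge3$. The first proposition provides the modified plane.

\begin{prop}\label{prop-plane}
For each prime $p$ there are a closed set $\Pi\subset T^*V$, a closed neighborhood $\Pi^+$ of $\Pi$, an open ball $B_*\subset V$ centered at $0$, and a constant $C_*$ as follows. The sets $\Pi$ and $\Pi^+$ are bounded in $\xi$ and invariant under a lattice of translations in $x$. For every column $Q$ with compact reduced microsupport:
\begin{enumerate}
\item[(a)] if ${\rm char}\,\bK=p$ and $\ms(Q)\cap\Pi=\emptyset$, then $\|\pi_!Q\|\le C_*$;
\item[(b)] if ${\rm char}\,\bK\ne p$ and $\ms(Q)\cap T^*B_*\subset\Pi^+$, then $\|Q_0\|\le1$.
\end{enumerate}
\end{prop}

By a Darboux ball in $M$ we mean a ball $B$ as in Lemma~\ref{lem-local}. We take $M'=D^*\bT$, with the torus and the radius so large that $\overline{B^+}$ lies over a chart of $\bT$, and we let $t_0$ be the constant of that lemma. A \emph{cutoff} is a smooth function with values in $[0,1]$.

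Removing a net of the planes $\Pi$ from an open set makes it small in characteristic $p$, and loses almost nothing in the other characteristics.

\begin{prop}\label{prop-step}
Let $Z\subset O\subset B$ with $Z$ compact and $O$ open. Let $p$ be a prime and $\eps>0$. There are a compact set $Z'$ and an open set $O'$, with $Z'\subset O'\subset O$, such that the following hold for all $0\le s\le t_0$ and all cutoffs $g,g'$.
\begin{enumerate}
\item[(a)] If $\supp g'\subset O'$, then $c_p(-sg')\ge-\eps$.
\item[(b)] If $\supp g\subset Z$, $\supp g'\subset O$ and $g'=1$ on $Z'$, then $sg\preceq_q^\eps sg'$ for every prime $q\ne p$.
\end{enumerate}
\end{prop}

Both theorems are deduced from the following global consequence.

\begin{prop}\label{prop-family}
Let $p_1,p_2,\dots$ be distinct primes and let $F\ge0$ be an autonomous Hamiltonian on $M$. There is a constant $C_F$ such that, for every $\eps>0$, one can assign a Hamiltonian $\Psi(a)$ to each $a\in c_{00}^+$ with $\|a\|_\infty\le1$ so that $\Psi(0)=0$ and
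\[
\Psi(a)\approx_{p_j}^\eps a_jF\quad\text{for all }j,\qquad
d_{\rm Hofer}(\varphi^1_{\Psi(a)},\varphi^1_{\Psi(b)})\le C_F\|a-b\|_\infty .
\]
\end{prop}

\section{Proofs}

\subsection{Proof of Lemma~\ref{lem-local}}

This is a low-energy argument of a familiar type; compare \cite{Hei12,GT23}. Choose concentric balls $B\Subset B_1\Subset B_2\Subset B^+$, and almost complex structures on $M$ and $M'$ which are standard on $B^+$. Let $\hbar>0$ be smaller than the area of every non-constant holomorphic sphere. Let it also be smaller than the monotonicity bound for non-constant curves in the complement of $\overline{B_1}$ passing through a point outside $B_2$.

Choose $h$ supported in $\overline{B_1}$ with $-2\le h\le0$ and $h\le-1$ on $B$, whose only critical point in $B_1$ is a non-degenerate minimum. Take $t_0<\hbar/10$ so small that $t_0h$ has no non-constant one-periodic orbit and $c_p(t_0h)=t_0\min h$. Note that $t_0h\le H$.

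We consider the Hamiltonians $0$, $t_0h$ and $H$, and linear homotopies between them. For transversality we replace them by $C^\infty$-small perturbations which agree on $B_2$ in the two manifolds. Errors that tend to zero with the perturbation are suppressed.

\medskip
\noindent\emph{Claim. If $u$ is a Floer or continuation cylinder of energy less than $\hbar$, then each loop $u(s,\cdot)$ lies in $B_2$ or is $C^1$-close to a constant loop.}
\medskip

Otherwise let the perturbation tend to zero. There is no bubbling, so after translation we obtain a non-constant solution of the unperturbed equation through a point outside $B_2$. It is holomorphic outside $B_1$, and by unique continuation it is nowhere locally constant there. If an end accumulates at a constant orbit outside $\overline{B_1}$, then it converges to that orbit and the puncture is removable \cite[Chapter 4]{MS12}. Monotonicity now gives energy greater than $\hbar$. This proves the claim.

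Loops of these two kinds have a \emph{preferred} capping, inside $B^+$ or by a small disk. By the claim, cylinders of energy less than $\hbar$ carry preferred cappings to preferred cappings.

Fix $0<a<t_0$ and put $C(H)=\CF_{\ge-5t_0}(H)/\CF_{\ge-a}(H)$. The orbits with preferred cappings span a direct summand $C^\circ(H)$. The corresponding complex $C^\circ(t_0h)$ has one generator $z$, the minimum. Let $w\in C^\circ(H)$ be its image under the monotone continuation map. The cylinders which define $w$ and the differential of $C^\circ(H)$ stay in $B_2$. Indeed, the action along them is at most $-a$, whereas a short loop outside $B_1$ has preferred action close to $0$. So the pair $(C^\circ(H),w)$ is the same for $M$ and $M'$.

In $\CF(0)$ the unit is a sum of constant orbits with preferred cappings. Its image in $C(t_0h)$ is therefore a multiple of $z$. This multiple is non-zero because $c_p(t_0h)<-a$. Thus the unit is represented in $\CF(H)$ by a cocycle of level at least $-2t_0$ which projects to a non-zero multiple of $w$.

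The boundary depth of $H$ is at most $2t_0$ \cite{Ush13}, so every coboundary of level at least $-2t_0$ has a primitive of level at least $-5t_0$. Consequently $c_p(H)\ge-a$ if and only if $w$ is exact in $C^\circ(H)$. This condition is the same in $M$ and $M'$. Since $c_p(H)\ge-t_0$ in both, the lemma follows.

\subsection{Proof of Lemma~\ref{lem-loop}}

We use the Seidel automorphism, in a form which needs only weak monotonicity. Let $R$ be obtained from $\bZ$ by inverting the order of the torsion of $H^*(M;\bZ)$. Then $\mathsf H=H^*(M;R)$ is free, say of rank $b$, and it reduces to the cohomology over $\bF_p$ and over $\bF_q$. Let $\Lambda_R$ be the universal Novikov ring over $R$, with valuation $\nu$.

Let $f$ be a generic $C^\infty$-small Hamiltonian, and write $o(1)$ for errors tending to zero with $f$. The loop identifies the Floer complex of $L\#f$ with that of $f$ for a time-dependent almost complex structure, up to a constant shift of action. There is $\hbar>0$, independent of $f$, such that each cylinder of the latter complex either consists of short loops or has energy at least $\hbar$. Cylinders of the first kind compute $\mathsf H$.

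After changing the filtration by $o(1)$, the complex therefore has the form $(C\otimes\Lambda_R,d_0+d_1)$. Here $(C,d_0)$ is a finite free complex with cohomology $\mathsf H$, and $d_1$ has positive valuation. By homological perturbation it is filtered homotopy equivalent to $\mathsf H\otimes\Lambda_R$ with some differential. That differential vanishes, since Floer cohomology has rank $b$. The PSS map thus gives $\Sigma\in GL(\mathsf H\otimes\Lambda_R)$ whose reduction modulo $p$ satisfies
\[
c_p(\alpha,L)=\nu(\Sigma_p\alpha)+o(1),
\]
and likewise for $q$.

Since $c_p(\alpha,0)=\nu(\alpha)$, property (P2) gives $\nu(\Sigma_p\alpha)\ge\nu(\alpha)+c_p(L)+o(1)$. Applied to $L\#\overline L=0$, it also gives $\nu(\Sigma_q^{-1}\alpha)\ge\nu(\alpha)+c_q(\overline L)+o(1)$. Hence
\[
\nu(\det\Sigma_p)\ge b\,c_p(L)+o(1),\qquad-\nu(\det\Sigma_q)\ge b\,c_q(\overline L)+o(1).
\]
The determinant of $\Sigma$ is a unit of $\Lambda_R$, so its leading coefficient is a unit of $R$. Therefore $\nu(\det\Sigma_p)=\nu(\det\Sigma_q)$. Add the two inequalities and let $f\to0$.

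\subsection{Proof of Proposition~\ref{prop-plane}}

\subsubsection*{Step 1: a critical circle which detects $p$}
Let $\Delta\subset\bR^2\subset V$ be the closed unit disk and let $\Theta=\partial\Delta$. In tubular coordinates $(\theta,z,y)\in S^1\times\mathbb C\times\bR^{n-3}$ around $\Theta$, put
\[
f={\rm Re}(e^{i\theta}z^p)+|y|^2 .
\]
Its critical set is $\Theta$. Extend $f$ to $V$. Since $\dim\Delta<n$, we may arrange that there is no other critical point on $\Delta$.

Each of the sets $\{\pm{\rm Re}(e^{i\theta}z^p)<0\}\subset S^1\times\mathbb C$ retracts to a circle which maps to $S^1$ with degree $\pm p$. Adding a non-degenerate quadratic form in further variables only shifts degrees. Hence:
\begin{equation}\label{eq-moore}
\begin{gathered}
\text{the local Morse cohomology of $\pm f$ along $\Theta$}\\
\text{is non-zero if and only if ${\rm char}\,\bK=p$.}
\end{gathered}
\end{equation}

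\subsubsection*{Step 2: a generating family}
Write $w=(\eta,u,v)\in V\times\bR^2$, and let
\[
\Gamma=\{(\eta,\vartheta,-\vartheta f(\eta))\mid\eta\in\Delta,\ 0\le\vartheta\le1\}.
\]
The critical points of $f(\eta)+uv$ on $\Gamma$ form $\Theta\times\{0\}$. Choose a proper function $S_0$ on $V\times\bR^2$, bounded below and equal to $f(\eta)+uv$ near $\Gamma$. We may arrange that, for some $\eps_0>0$, its critical set in $\{|S_0|\le\eps_0\}$ is exactly $\Theta\times\{0\}$. Put $X=\{-\eps_0<S_0\le\eps_0\}$. By \eqref{eq-moore}, $H_c^*(X;\bK)\ne0$ when ${\rm char}\,\bK=p$.

Let $\chi$ be a cutoff on $V$ with $\chi(0)=0$, equal to $1$ outside a small ball around $0$. Define
\[
S^\circ(x,w)=f(\eta)+x\cdot\eta+(u-\chi(x))\big(v+\chi(x)f(\eta)\big).
\]
The solutions of $\partial_wS^\circ=0$ are the points
\[
j(\eta)=\big(x,\eta,\chi(x),-\chi(x)f(\eta)\big)\quad\text{with }x=-df(\eta),
\]
and at these points $\partial_xS^\circ=\eta$. For $\eta\in\Delta$, the $w$-component of $j(\eta)$ lies in $\Gamma$, and $S_0$ takes the value $(1-\chi(x)^2)f(\eta)$ there. On $\Delta$ the differential $df$ vanishes only on $\Theta$, where $f=0$. So this value is less than $\eps_0$ in absolute value if the ball in the definition of $\chi$ is small enough.

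Put $S=S_0+\kappa\,(S^\circ-S_0)$. Here $\kappa(x,w)$ is a cutoff equal to $1$ near $j(\Delta)$, with compact support in the region where $|S_0|<\eps_0$ and $S_0=f+uv$. Then $S(0,\cdot)=S_0$. Also $S=S_0$ near $\partial X$, and for $x$ outside a compact set.

\subsubsection*{Step 3: general position}
Let $Y=\{(-df(\eta),\eta)\mid\eta\in\Delta\}$. Call a point $(x,w)\in(V\times\overline X)\setminus j(\Delta)$ \emph{bad} if $\partial_wS=0$ and $(x,\partial_xS)\in Y$. The bad points form a compact set which avoids $j(\Delta)$, $\{x=0\}$ and $V\times\partial X$. Let $\kappa'$ be a compactly supported cutoff, equal to $1$ near the bad set, whose support avoids these three sets.

Add $\kappa'\cdot(a\cdot x+b\cdot w)$ to $S$, with $(a,b)\in\bR^{2n+2}$ small. Any bad point of the new function lies where $\kappa'=1$. It therefore gives a solution of
\[
(a,b)=(\eta'-\partial_xS,\,-\partial_wS)\quad\text{at }(-df(\eta'),w),\qquad\eta'\in\Delta ,
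\]
where $S$ is the old function. The pairs $(\eta',w)$ form a space of dimension $n+4$, and $n+4<2n+2$ because $n\ge3$. So for almost every small $(a,b)$ there is no bad point. Fix such a perturbation and call it $S$ again.

Choose a ball $B_*$ containing $-df(\Delta)$ such that $S=S_0$ for $x$ outside a compact subset of $B_*$. Extend $S$ periodically in $x$ from a cube containing $\overline{B_*}$, and put
\[
\Pi=\{(x,\partial_xS(x,w))\mid w\in\overline X,\ \partial_wS(x,w)=0\}.
\]
This set is closed, periodic in $x$ and bounded in $\xi$. It has two further properties:
\begin{equation}\label{eq-Pi}
\Pi\cap T_0^*V=\{0\}\times\Theta,\qquad\Pi\subset\{(-df(\eta),\eta)\mid\eta\in V\}\ \text{ near }Y.
\end{equation}
The first holds because $S(0,\cdot)=S_0$, and the second because there are no bad points.

\subsubsection*{Step 4: proof of (a)}
Consider the row
\[
P_S=\pi_!\,\bK_{\{w\in X,\ t\ge S(x,w)\}}\in\cT(V),
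\]
where $\pi$ forgets $w$. The estimate for proper direct images gives $\ms(P_S)\subset\Pi$. The boundary of $X$ does not contribute. Indeed, there $S=S_0$, and the $w$-component of a non-zero covector in the microsupport is a strictly negative multiple of $dS_0\ne0$.

Let $C_0=\sup|S|$ over $V\times X$. The morphism $\tau_{2C_0}$ of $R\Gamma_c(X)\otimes\e^{C_0}$ factors through $P_S$. If $\ms(Q)$ is compact and misses $\Pi$, then $\langle P_S,Q\rangle=0$ by Lemma~\ref{lem-cone}(3). In characteristic $p$ we have $R\Gamma_c(X)\ne0$, so $\|\pi_!Q\|\le2C_0=:C_*$.

\subsubsection*{Step 5: proof of (b)}
Let ${\rm char}\,\bK\ne p$. We pass to the Fourier transform, with coordinates $(\eta,\zeta)=(\xi,-x)$, and write $\widehat\Pi$ for the image of $\Pi$. By (S2), $Q_0\cong\pi_!\widehat Q[n]$. By \eqref{eq-Pi}, the set $\widehat\Pi$ meets $\{\zeta=0\}$ exactly in $\Theta$. Also by \eqref{eq-Pi}, there are bounded convex open sets $\Omega'\Subset\Omega$ containing $\Delta$, and $r>0$, such that the tube
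\[
U=\{\eta\in\overline\Omega,\ |\zeta-df(\eta)|\le3r\}
\]
lies in $\{\zeta\in B_*\}$ and meets $\widehat\Pi$ only in the graph of $df$.

Choose a cutoff $h$ equal to $1$ near $\Theta$. Let it be supported in a tubular neighborhood of $\Theta$ inside $\Omega'$, on which $|df|\le r/2$ and $f$ has no other critical point. Choose $s_1>0$ so small that, for $0\le s\le s_1$:
\begin{itemize}
\item $|s\,dh|\le r/2$;
\item the critical set of $f-sh$ in $\supp h$ is $\Theta$;
\item the graph of $s\,dh$ over $\supp(1-h)$ has positive distance from $\widehat\Pi$.
\end{itemize}
Let $\Pi^+$ be the closed $\delta$-neighborhood of $\Pi$, and let $Q$ be as in (b). For small $\delta$, the set $\ms(\widehat Q)$ misses the graphs in the last item. Moreover, it meets $U$ only in $\{|\zeta-df|\le\lambda\}$, where $\lambda\to0$ as $\delta\to0$.

Consider the rows
\[
P=\Cone(\e^0\to\e^{-s_1h}),\qquad P'=\Cone(\e^{-s_1h}\to\e^{-s_1}).
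\]
The set $\ms(P')$ lies in the graphs of $0$ and $s_1dh$ over $\supp(1-h)$. Hence $\langle P',\widehat Q\rangle=0$, and so
\[
(\pi_!\widehat Q)/\tau_{s_1}\cong\langle P,\widehat Q\rangle\cong\langle P\star\e^f,\ \widehat Q\star\e^{-f}\rangle .
\]

The row $P\star\e^f$ has reduced microsupport in $\supp h\times\{|\zeta|\le r\}$. Up to shift, the stalk of $\pi_!(P\star\e^f)$ at $t$ is
\[
H_c^*\big(\{-f\le t<-f+s_1h\}\big).
\]
As $s$ goes from $0$ to $s_1$, the functions $-f+sh$ change only on $\supp h$. Their only critical set there is $\Theta$, with critical value $s$. So this group is either zero or the local Morse cohomology of $-f$ along $\Theta$. By \eqref{eq-moore}, $\pi_!(P\star\e^f)=0$.

Apply Lemma~\ref{lem-band} to the column $\widehat Q\star\e^{-f}$. It gives $s_2>0$, independent of $\delta$, $\bK$ and $Q$, such that
\[
\big\|\big((\pi_!\widehat Q)/\tau_{s_1}\big)/\tau_{s_2}\big\|\le2\lambda\diam\Omega' .
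\]
Fix $\delta$ so small that the right-hand side is less than $\min\{s_1,s_2,1\}$. Two applications of Lemma~\ref{lem-size}(3) give $\|Q_0\|\le1$.

\subsection{Proof of Proposition~\ref{prop-step}}

By Lemma~\ref{lem-local} we may compute in $D^*\bT$, where (S4) applies. The kernels of our Hamiltonians agree with $\one$ outside a chart. So the sizes of the cones below can be computed on $V$.

Choose an open set $O_1$ with $Z\subset O_1\Subset O$, and a number $R$ with $O\subset\{|x|\le R\}$. Let $\Xi\subset V$ be a lattice such that every point of $V$ is within a small distance $\varrho$ of $\Xi$. For an integer $k\ge1$ put
\[
\Pi_k=\bigcup_{\xi_0\in\Xi}\big((0,\xi_0)+k^{-1}\Pi\big),\qquad
\Pi_k^+=\bigcup_{\xi_0\in\Xi}\big((0,\xi_0)+k^{-1}\Pi^+\big).
\]
We take $O'=O\setminus\Pi_k$ and $Z'=\overline{O_1}\setminus{\rm int}\,\Pi_k^+$, choosing first $\varrho$ small and then $k$ large. The map $(x,t)\mapsto(kx,k^2t)$ dilates reduced microsupports by $k$ and multiplies sizes by $k^2$. This lets us apply Proposition~\ref{prop-plane} to each rescaled plane.

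\subsubsection*{Proof of (a)}
Let $\bK=\bF_p$ and $\cC=\Cone(\cK_{-sg'}\to\one)$. By Lemma~\ref{lem-cone}(1), each column $E$ of $\cC$ has compact reduced microsupport in $O\setminus\Pi_k$. For $\xi_0\in\Xi$, Proposition~\ref{prop-plane}(a), applied to the rescaling of $E\star\e^{-x\cdot\xi_0}$, gives $\|\widehat E_{\xi_0}\|\le C_*k^{-2}$.

Since $E$ is supported over $\{|x|\le R\}$, the morphism $\tau_{2R|\eta-\xi_0|}$ of $\widehat E_\eta$ factors through a translate of $\widehat E_{\xi_0}$. Hence $\|\widehat E\|\le C_*k^{-2}+2R\varrho$. Fourier inversion and Lemma~\ref{lem-size}(2) give
\[
\|\cC\|\le(n+1)(C_*k^{-2}+2R\varrho).
\]
For small $\varrho$ and all large $k$, this is less than $\eps/(2n+3)$. Then $\tau_\eps$ kills $\Hom(\one,\cC)$, so $\tau_\eps\colon T_{-\eps}\one\to\one$ lifts to $\cK_{-sg'}$. By (S4), $c_p(-sg')\ge-\eps$.

\subsubsection*{Proof of (b)}
Keep $\Xi$ fixed. For a compact set $A\subset O_1$, let $\mu_k(A)$ be the supremum of $\|\langle P,Q\rangle\|$ over all fields $\bF_q$ with $q\ne p$, all rows $P$ with $\ms(P)\subset A$, and all columns $Q$ with $\ms(Q)\cap O_1\subset\Pi_k^+$. Call $A$ \emph{negligible} if $\mu_k(A)\to0$ as $k\to\infty$. We show that every compact $A\subset O_1$ is negligible.

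First, every point $(x_0,\xi_0)\in O_1$ has a negligible compact neighborhood. If $\xi_0\notin\Xi$, a small neighborhood misses $\Pi_k^+$ for large $k$, and Lemma~\ref{lem-cone}(3) applies.

If $\xi_0\in\Xi$, we translate in $\xi$ and assume that $\xi_0=0$. Choose balls $\Omega'\Subset\Omega$ around $x_0$, and $r>0$, such that $\Omega\times\{|\xi|\le3r\}\subset O_1$ and $0$ is the only point of $\Xi$ with $|\xi|\le3r$. For large $k$, Lemma~\ref{lem-band} applies with $\lambda=O(1/k)$ and with $s$ independent of $k$. The resulting column satisfies $\ms(Q')\cap T^*\Omega'\subset k^{-1}\Pi^+$. For large $k$, there is a point $y$ of the period lattice of $k^{-1}\Pi^+$ with $y+k^{-1}B_*\subset\Omega'$. Proposition~\ref{prop-plane}(b) gives $\|Q'_y\|\le k^{-2}$. Therefore $\|\langle P,Q\rangle/\tau_s\|=O(1/k)$, uniformly over all rows with $\ms(P)\subset\Omega'\times\{|\xi|\le r\}$. Lemma~\ref{lem-size}(3) gives the same bound for $\|\langle P,Q\rangle\|$.

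Next suppose that $A\subset{\rm int}A_1\cup{\rm int}A_2$, with $A_1$ and $A_2$ negligible. Choose a cutoff $\psi$ supported in $A_1$ with $A\cap\supp(1-\psi)\subset{\rm int}A_2$. For a row with $\ms(P)\subset A$, the object $P/\tau_s$ is an extension of
\[
P\circ\cC_{s\psi}\qquad\text{and}\qquad P\circ\cK_{s\psi}\circ\cC_{s(1-\psi)}.
\]
For a small fixed $s$, Lemma~\ref{lem-cone}(1) places their reduced microsupports in $A_1$ and $A_2$ respectively. Thus $\|\langle P,Q\rangle/\tau_s\|\le\mu_k(A_1)+\mu_k(A_2)$, and $A$ is negligible by Lemma~\ref{lem-size}(3). Induction over a finite cover shows that every compact $A\subset O_1$ is negligible.

Now take $k$ so large that $\mu_k(Z)<\eps/(2n+3)$. Let $\bK=\bF_q$, let $s,g,g'$ be as in (b), and consider the triangles
\[
\cK_{-sg}\to\one\to\cC,\qquad\cK_{sg'}\to T_s\one\to\cC' .
\]
The rows of $\cC$ have reduced microsupport in $Z$. The columns of $\cC'$ have reduced microsupport in $\supp(1-g')$, which meets $O_1$ inside $\Pi_k^+$. By base change, $\|\cC\circ\cC'\|\le\mu_k(Z)$.

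The obstruction to lifting the continuation morphism $\one\to\cK_{sg'}$ to $\cK_{-sg}\circ\cK_{sg'}$ is a class $o\in\Hom(\one,\cC\circ\cK_{sg'})$. Its image in $\Hom(\one,T_s\cC)$ is the obstruction to lifting $\tau_s\colon\one\to T_s\one$ to $T_s\cK_{-sg}=\cK_{s-sg}$. This image vanishes because $s-sg\ge0$. So $o$ comes from $\Hom(\one,\cC\circ\cC'[-1])$, and $\tau_\eps$ kills it by Lemma~\ref{lem-size}(2).

We obtain a morphism $T_{-\eps}\one\to\cK_{-sg}\circ\cK_{sg'}$ whose composite to $T_s\one$ is $\tau_{s+\eps}$. By (S4), $c_q(\overline{sg}\#sg')\ge-\eps$.

\subsection{Proof of Proposition~\ref{prop-family}}

For cutoffs, write $\alpha\prec\beta$ if $\beta=1$ near $\supp\alpha$. Such cutoffs Poisson commute.

\subsubsection*{Step 1: one pair of cutoffs}
Let $\alpha\prec\beta$ be supported in a Darboux ball, and let $\eps'>0$. Starting from $(\alpha^0,\beta^0)=(\alpha,\beta)$, we define pairs $\alpha^j\prec\beta^j$ inductively. Apply Proposition~\ref{prop-step} to
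\[
Z=\supp\alpha^{j-1},\qquad O={\rm int}\{\beta^{j-1}=1\},
\]
with the prime $p_j$ and the error $2^{-j}\eps'$. Then choose $\alpha^j\prec\beta^j$ supported in $O'$, with $\alpha^j=1$ on $Z'$.

Put $G^j=\beta^{j-1}-\beta^j$. Since $\beta^j\prec\beta^{j-1}$, these functions are non-negative, they commute with each other and with $\beta$, and $\sum_jG^j\le\beta$.

Let $0\le s\le t_0$ and work in characteristic $p_j$. Part (b) of Proposition~\ref{prop-step}, applied to the primes $p_1,\dots,p_{j-1}$, gives
\[
s\alpha^0\preceq s\alpha^1\preceq\dots\preceq s\alpha^{j-1}\le s\beta^{j-1}.
\]
Part (a) gives $s\beta^{j-1}\preceq sG^j$, because $\overline{s\beta^{j-1}}\#sG^j=-s\beta^j$. The errors add up to at most $\eps'$, so
\begin{equation}\label{eq-shell}
s\alpha\preceq_{p_j}^{\eps'}sG^j\qquad\text{for all }0\le s\le t_0 .
\end{equation}

For $a\in c_{00}^+$ with $\|a\|_\infty\le1$, put $G(a)=\sum_ja_jG^j$. Then $G(a)\ge a_jG^j$ and $\beta-G(a)\ge(1-a_j)G^j$. Apply \eqref{eq-shell} with the amplitudes $sa_j$ and $s(1-a_j)$. Since $\beta$ commutes with $\alpha$ and with $G(a)$, property (P3) turns the result into
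\begin{equation}\label{eq-sandwich}
sa_j\alpha\ \preceq_{p_j}^{\eps'}\ sG(a)\ \preceq_{p_j}^{\eps'}\ s(a_j\alpha+\beta-\alpha).
\end{equation}
We also have $|G(a)-G(b)|\le\|a-b\|_\infty$.

\subsubsection*{Step 2: a general function}
Write $F=\rho_1+\dots+\rho_m$, with each $\rho_i\ge0$ supported in a Darboux ball, and put $C_F=2\sum_i\max\rho_i$. Let $\delta>0$. For each $i$ and each integer $d\ge1$ with $d\delta<\max\rho_i$, choose $\alpha\prec\beta$ supported in $\{\rho_i>d\delta\}$, with $\alpha=1$ on $\{\rho_i\ge(d+1)\delta\}$. List all these pairs as $(\alpha_l,\beta_l)$ for $1\le l\le\ell$. Then $2\ell\delta\le C_F$ and
\[
F-2m\delta\le\delta\sum_l\alpha_l\le\delta\sum_l\beta_l\le F .
\]

Let $N$ be so large that $s=\delta/N$ is below the constant $t_0$ of each of the $m$ balls. Let $G_l(a)$ be given by Step~1 for the $l$-th pair, and define
\[
\Psi(a)=\big(sG_1(a)\#\cdots\#sG_\ell(a)\big)^{\#N}.
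\]
Multiply the inequalities \eqref{eq-sandwich} over $l$. By \eqref{eq-trotter}, the two outer products are uniformly within $2m\delta/N+O(N^{-2})$ of $a_jF/N$. The constant in $O(N^{-2})$ depends only on $\delta$ and the pairs $(\alpha_l,\beta_l)$. Taking the $N$-th power, we find that $\Psi(a)\approx_{p_j}a_jF$ with error at most
\[
2m\delta+O(N^{-1})+N\ell\eps' .
\]
Choosing $\delta$, $N$ and $\eps'$ in this order makes the error less than $\eps$. Finally, the Hofer metric is bi-invariant, so
\[
d_{\rm Hofer}(\varphi^1_{\Psi(a)},\varphi^1_{\Psi(b)})\le N\ell\cdot2s\|a-b\|_\infty\le C_F\|a-b\|_\infty .
\]

\subsection{Proof of Theorem~\ref{thm-B}}

Fix a prime $p$. Let $\mathcal G$ be the set of Hamiltonians $K$ with the following property: for every $\eps>0$ there is $H$ with $H\approx_p^\eps K$ and $H\approx_q^\eps0$ for all primes $q\ne p$. This set is closed under $\#$, under inverses, and under limits for the relation $\approx_p$.

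Proposition~\ref{prop-family}, applied to an enumeration of all primes, shows that $\mathcal G$ contains the non-negative autonomous Hamiltonians. Every autonomous Hamiltonian is a difference $F-F'$ of two of these. By \eqref{eq-trotter} it is a limit of $\big((F/N)\#(-F'/N)\big)^{\#N}$, so it lies in $\mathcal G$.

For a general $K$, divide $[0,1]$ into $N$ equal intervals. Up to homotopy, the flow of $K$ is a product of $N$ flows, whose Hamiltonians are within $O(N^{-2})$ of the autonomous Hamiltonians $K_{i/N}/N$. So $K\in\mathcal G$. The theorem follows by multiplying the approximations for the finitely many non-zero $H_p$.

\subsection{Proof of Proposition~\ref{prop-flat}}

Let $p_1,p_2,\dots$ be the primes which do not divide the order of the torsion of $H^*(M;\bZ)$. For $k\ge1$, let $\Psi_k$ be given by Proposition~\ref{prop-family} for $F\equiv1$ and the error $2^{-k-2}\eps$. The Lipschitz constant $C_F$ does not depend on $k$.

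For $a\ne0$ put
\[
a^{(k)}=t_k(a)\,\frac{a}{\|a\|_\infty},\qquad t_k(a)=\min\big\{1,\max\{0,\|a\|_\infty-k+1\}\big\},
\]
and put $0^{(k)}=0$. Only finitely many $a^{(k)}$ are non-zero, and $\sum_ka^{(k)}=a$. Define
\[
H_a=\Psi_1(a^{(1)})\#\Psi_2(a^{(2)})\#\cdots,\qquad\Phi(a)=\varphi^1_{H_a}.
\]

For the upper bound, suppose that $\|a\|_\infty\ge\|b\|_\infty>0$. Then $t_k(a)\ge t_k(b)$ for all $k$, so
\[
\sum_k\|a^{(k)}-b^{(k)}\|_\infty\le\|a\|_\infty-\|b\|_\infty+\|b\|_\infty\Big\|\frac a{\|a\|_\infty}-\frac b{\|b\|_\infty}\Big\|_\infty\le3\|a-b\|_\infty .
\]
The same bound is clear for $b=0$. Hence $d_{\rm Hofer}(\Phi(a),\Phi(b))\le3C_F\|a-b\|_\infty$.

For the lower bound, put $H=\overline{H_a}\#H_b$ and $d_j=b_j-a_j$. For every $j$, the Hamiltonian $H_a$ is $\approx_{p_j}^{\eps/4}$ to the constant $a_j$. Therefore $H\approx_{p_j}^{\eps/2}d_j$, that is,
\[
c_{p_j}(H)\ge d_j-\eps/2,\qquad c_{p_j}(\overline H)\ge-d_j-\eps/2 .
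\]
Every Hamiltonian with time-one map $\Phi(a)^{-1}\Phi(b)$ has the form $K=H\#L$, where $L$ generates a loop. By (P4) and (P2), for all $i$ and $j$,
\begin{align*}
c_\bZ(K)&\le c_{p_j}(K)\le c_{p_j}(L)-c_{p_j}(\overline H)\le c_{p_j}(L)+d_j+\eps/2,\\
c_\bZ(\overline K)&\le c_{p_i}(\overline K)\le c_{p_i}(\overline L)-c_{p_i}(H)\le c_{p_i}(\overline L)-d_i+\eps/2 .
\end{align*}
Lemma~\ref{lem-loop} now gives $-c_\bZ(K)-c_\bZ(\overline K)\ge d_i-d_j-\eps$. Since $d_j=0$ for large $j$, the maximum of $d_i-d_j$ over $i$ and $j$ is at least $\|a-b\|_\infty$. Taking the infimum over $K$, we conclude that $d_{\gamma_\bZ}(\Phi(a),\Phi(b))\ge\|a-b\|_\infty-\eps$. \qed

\end{document}
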